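\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,latexsym}
\usepackage[leqno]{amsmath}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\def\L{{\cal L}}
\def\G{{\cal G}}
\def\O{{\cal O}}
\def\H{{\mathbb H}^3}
\def\B{{\bf B}}
\def\e{\varepsilon}
\def\inj{{\rm inj}}
\def\dist{{\rm dist}}
\def\vol{{\rm vol}}
\def\area{{\rm area}}

\begin{document}

\title{Riemann surfaces without a Schottky uniformization of dimension at most one, and the higher genus Dedekind product}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.}
We show that in every sufficiently large genus there are compact Riemann surfaces all of whose Schottky uniformizations have limit sets of Hausdorff dimension at least $1+\kappa$, where $\kappa>0$ is an absolute constant. Almost all high degree coverings of a fixed surface have such a gap. We give three applications. First, a Weil--Petersson random surface of large genus has no Schottky uniformization of dimension at most one. Second, there are open subsets of Hurwitz spaces on which the Poincar\'e series for the canonical bidifferential fails to converge absolutely for every choice of Schottky group. Third, the same holds for the product which generalizes the Dedekind eta-function in the formula for the determinant of the Laplacian.

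\vskip0.4cm
Short title: ``Schottky uniformizations of small dimension''

\section{Introduction}

A Schottky group of rank $g$ is a free, purely loxodromic Kleinian group $\Gamma$ with $g$ generators and non-empty domain of discontinuity $\Omega$. The quotient $\L=\Omega/\Gamma$ is a compact Riemann surface of genus $g$. By Koebe's theorem every compact Riemann surface arises in this way, and for $g\geq2$ it does so in infinitely many ways, one for each handlebody bounded by $\L$. Denote by $\Lambda$ the limit set of $\Gamma$ and by $\delta(\Gamma)$ its Hausdorff dimension.

The quantity studied in this paper is
\begin{equation}\label{defdelta}
\delta(\L)=\inf\{\delta(\Gamma):\ \Omega(\Gamma)/\Gamma\cong\L\}.
\end{equation}
We let $\Gamma$ run over all torsion-free convex cocompact Kleinian groups. In particular all Schottky uniformizations of $\L$ are allowed.

This number decides whether the basic analytic objects on $\L$ have expansions like those of genus one. If $\delta(\Gamma)<1$, the canonical meromorphic bidifferential is the sum of the absolutely convergent Poincar\'e series
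\begin{equation}\label{burnside}
W(z,w)=\sum_{\gamma\in\Gamma}\frac{\gamma'(z)\,dz\,dw}{(\gamma z-w)^2}\;.
\end{equation}
Series of this kind go back to Burnside \cite{Bur}, and are a standard tool for computing finite-gap solutions of integrable equations \cite[Ch.~5]{BBEIM}.

The regular part of $W$ on the diagonal defines the isomonodromic tau-function of Hurwitz Frobenius manifolds. Kokotov and Korotkin \cite{KK} expressed this function through theta-functions and prime-forms, and obtained from it a higher genus analog of the Ray--Singer formula for the determinant of the Laplacian in the Poincar\'e metric. In genus one the main factor of the tau-function is the square of the Dedekind eta-function. Its counterpart in higher genus is Zograf's product
\begin{equation}\label{zograf}
F=\prod_{\{\gamma\}}\prod_{m=1}^\infty(1-q_\gamma^m),
\end{equation}
taken over the primitive conjugacy classes of $\Gamma$, with multipliers $|q_\gamma|<1$ (see \cite{MT,MP}). It also converges absolutely for $\delta(\Gamma)<1$.

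Individual Schottky groups for which (\ref{burnside}) diverges have long been known \cite{Aka}. The question that matters for applications is whether one can always choose the group so that it converges, that is, whether $\delta(\L)<1$ for every $\L$. This is true for real curves of dividing type, which have Fuchsian Schottky uniformizations, and for surfaces close to a maximally degenerate curve. The preprint \cite{Hou} asserts that it is true for all $\L$.

Our aim is to show that it is false, and that in large genus it fails for most surfaces. The theorem below therefore contradicts the assertion of \cite{Hou}.

By a random $N$-sheeted covering of a compact surface $\Sigma$ we mean the unramified covering defined by a uniformly chosen homomorphism $\pi_1(\Sigma)\to S_N$.

\begin{theorem}\label{main}
Let $\Sigma$ be a compact Riemann surface of genus $h\geq2$. There is $\kappa>0$, depending only on $\Sigma$, such that with probability tending to one as $N\to\infty$ a random $N$-sheeted covering $\L$ of $\Sigma$ is connected and satisfies
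$$\delta(\L)\geq1+\kappa .$$
In particular, taking $h=2$ and $g=N+1$, there are absolute constants $\kappa>0$ and $g_0$ such that in every genus $g\geq g_0$ some Riemann surface has no Schottky uniformization of dimension less than $1+\kappa$.
\end{theorem}

Section 2 contains the proof. We show that if $\L$ has few short loops and $\delta(\Gamma)$ is not much larger than one, then $\Lambda$ looks like a round circle from most points of $\L$ (Theorem \ref{round}). Reflection in these circles gives an almost isometric involution on most of $\L$. There are only about $g^{g}$ coverings with such an involution, out of about $g^{2g}$.

Theorem \ref{round} is a large genus counterpart of Bowen's rigidity theorem for quasi-circles \cite{Bow}; see \cite{BJ,CT} for its extensions to a single Kleinian group. Those results do not apply here, since the limit set of a Schottky group is a Cantor set and may have dimension less than one. We use Sullivan's relation between $\delta(\Gamma)$ and the spectrum of $\H/\Gamma$ \cite{Sul}, Epstein's horospheres \cite{Ep}, and the bounded area cocycle as in \cite{Gr}. The comparison with the count $g^{2g}$ follows the method of \cite{GPY,KM}.

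In Section 3.1 we transfer the result to the Weil--Petersson measure. Sections 3.2 and 3.3 draw the consequences for the tau-function and for the determinant of the Laplacian.

\section{Proof of the main theorem}

Fix $\e_0\in(0,1)$. All surfaces in this section have injectivity radius at least $\e_0$ in the Poincar\'e metric. The letter $C$ denotes constants depending only on $\e_0$, unless stated otherwise.

Let $\L=\Omega/\Gamma$ have genus $g$, with $\Gamma$ as in (\ref{defdelta}), and put $M=\H/\Gamma$. We use three standard facts. The manifold $M\cup\L$ is compact. The set $\Lambda$ has measure zero. The bottom $\lambda_0$ of the $L^2$ spectrum of $M$ is
\begin{equation}\label{sullivan}
\lambda_0=1\quad\hbox{if }\delta(\Gamma)\leq1,\qquad \lambda_0=\delta(\Gamma)(2-\delta(\Gamma))\quad\hbox{otherwise}
\end{equation}
(see \cite{Sul}).

\subsection{The Poincar\'e metric seen from hyperbolic space}

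Write $d$, $dA$ and $B(z,r)$ for the distance, the area element and the balls of the Poincar\'e metric on $\Omega$. Points in different components are at infinite distance. Let $\inj(z)$ be the injectivity radius of $\L$ at the image of $z$. Distance in $\H$ is denoted by $\dist$.

A point $x\in\H$ identifies the sphere at infinity with the unit sphere in $T_x\H$. We then say that the sphere is {\it seen from $x$}. Let $e_z$ be the unit vector at $x$ pointing to $z$, and let $\omega_x$ be the normalized area measure seen from $x$. For $z\in\Omega$ let $\beta(x,z)$ be the ratio of the Poincar\'e length element to the round length element seen from $x$. Then
\begin{equation}\label{poisson}
d\omega_x=\frac{dA}{4\pi\beta(x,\cdot)^2},\qquad \nabla_x\log\beta(x,z)=-e_z,
\end{equation}
and $\beta(\cdot,z)^{-2}$ is harmonic.

The points $x$ for which $z$ is a critical point of $\beta(x,\cdot)$ form a geodesic ending at $z$. We parametrize it as $x_z(s)$, where $\beta(x_z(s),z)=e^{-s}$, and put $o_z=x_z(0)$. Define
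$$t(x)=-\log\min_{z\in\Omega}\beta(x,z),\qquad M_T=\{t\leq T\}/\Gamma .$$
The minimum exists because $\beta(x,z)\to\infty$ as $z\to\Lambda$. Thus every $x$ is of the form $x_z(t(x))$. The function $t$ is $\Gamma$-invariant and $1$-Lipschitz, and it tends to $+\infty$ at $\Omega$. Hence $M_T$ is compact.

\begin{lemma}\label{geom}
There are constants $r_0,T_0>0$, depending only on $\e_0$, with the following properties.
\begin{itemize}
\item[(a)] Seen from $o_z$, the disc of radius $r_0$ about $z$ lies in $B(z,1)$. On it $\log\beta(o_z,\cdot)$ and its first three derivatives are bounded by $C$.
\item[(b)] We have $t(o_z)\leq C$, and $t\leq C$ on every geodesic with both ends in $\Lambda$. Moreover,
$$\dist(x,o_z)\leq C+\max\{0,\,t(x),\,\log\beta(x,z)\}.$$
\item[(c)] The map $(z,s)\mapsto x_z(s)$ is a diffeomorphism of $\Omega\times[T_0,\infty)$ onto $\{t\geq T_0\}$, under which $t=s$. For $s\geq0$ and $x=x_z(s)$ we have $\omega_x(\Omega\setminus B(z,1))\leq Ce^{-2s}$, and this is less than $1/2$ for $s\geq T_0$.
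\item[(d)] For $s\geq0$ we have $\vol(M_{s+1}\setminus M_s)\leq Ce^{2s}g$. If $\lambda_0\geq1/2$, then also $\vol(M_0)\leq Cg$.
\item[(e)] For all $x$ and $D$ we have $\area\{z\in\Omega:\dist(o_z,x)\leq D\}\leq4\pi e^{2D}$.
\end{itemize}
\end{lemma}

{\it Proof.} The universal covering map of the component of $\Omega$ containing $z$ is univalent on a hyperbolic disc of radius $\e_0$ centred over $z$. Once their $2$-jets are normalized by a M\"obius map, such univalent maps form a compact family. This gives (a). It also shows that the differential of $(z,s)\mapsto x_z(s)$ in $z$ is at most $Ce^{|s|}$.

If $\varphi$ is the angle between $z$ and $w$ seen from $o_z$, then
\begin{equation}\label{angle}
\beta(x_z(s),w)=\beta(o_z,w)\left(e^{s}\sin^2\frac\varphi2+e^{-s}\cos^2\frac\varphi2\right).
\end{equation}
Seen from $x=x_z(s)$, the complement of the disc in (a) is a cap of radius $O(e^{-s})$. This gives the measure estimate in (c). For large $s$ the point $x$ cannot lie on a geodesic with both ends in $\Lambda$, since $\Lambda$ is contained in that cap. Also $\beta(x,\cdot)$ is small outside a small cap, by (\ref{angle}), so $x$ is not one of the points $o_w$. This proves the first two claims of (b).

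For the third claim use the ball model centred at $o_z$, in which $\beta(x,w)=\beta(o_z,w)|x-w|^2/(1-|x|^2)$. If $|x-z|\geq r_0/2$, take $w=z$. Otherwise take for $w$ the radial projection of $x$, which lies in the disc of (a).

We have $\beta(o_z,\cdot)\geq1/C$ everywhere and $\log\beta(o_z,w)=O(\varphi^2)$ near $z$. So (\ref{angle}) shows that for $s\geq T_0$ the point $z$ is the unique minimum of $\beta(x_z(s),\cdot)$, and that it is non-degenerate. This completes (c).

The first claim of (d) follows from the bound on the differential. For the second, insert into $\int|\nabla f|^2\geq\lambda_0\int f^2$ the function which equals $1$ on $M_0$, equals $1-t$ on $M_1\setminus M_0$, and vanishes elsewhere. Finally, $\beta(x,z)\leq e^D$ on the set in (e), so (e) follows from (\ref{poisson}). $\Box$

\medskip
We shall use several times the unfolding identity
\begin{equation}\label{unfold}
\int_\L\int_{\H}f(z,x)\,dx\,dA(z)=\int_M\int_\Omega f(z,x)\,dA(z)\,dx,
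\end{equation}
valid for every $\Gamma$-invariant $f\geq0$.

\subsection{An approximate subsolution}

For a parameter $R\geq2$ define $\Gamma$-invariant functions on $\H$ by
$$u(x)=(\omega_x\times\omega_x)\{(z,w):d(z,w)>R\},\qquad m(x)=(\omega_x\times\omega_x)\{(z,w):R<d(z,w)\leq2R\}.$$
The function $u$ is smooth and positive. Let $K(z,w)$ be the indicator of $\{d>R\}$. By (\ref{poisson}),
\begin{equation}\label{deru}
\nabla u=4\iint K\,e_z\,d\omega_x\,d\omega_x,\qquad \Delta u=8\iint K\,\langle e_z,e_w\rangle\,d\omega_x\,d\omega_x .
\end{equation}
In this section $\Delta$ is the non-positive Laplacian of $\H$. In particular $|\nabla u|\leq4u$ and $|\Delta u|\leq8u$. By Lemma \ref{geom}(c), $u\leq Ce^{-2t}$ where $t\geq0$. Put $\psi=\sqrt u$ and
\begin{equation}\label{defE}
E=\psi\,(\Delta\psi+\psi)=u+\frac12\Delta u-\frac{|\nabla u|^2}{4u},\qquad\hbox{so that}\quad |E|\leq9u .
\end{equation}

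The model to keep in mind is the kernel $K_\Theta$, equal to one on the pairs separated by a round circle $\Theta$ and to zero on the other pairs. If $\Pi$ is the plane bounded by $\Theta$, this kernel gives
\begin{equation}\label{model}
u(x)=\frac1{2\cosh^2\dist(x,\Pi)},\qquad E=0 .
\end{equation}

\begin{lemma}\label{caps}
Consider a sequence of groups, parameters $R_k$ and points $x_k$ with $m(x_k)\to0$. Then $\liminf E(x_k)\geq0$. If in addition $E(x_k)\to0$ and $\liminf u(x_k)>0$, then a subsequence of the kernels $K$, seen from $x_k$, converges in $L^1$ to $K_\Theta$ for some circle $\Theta$.
\end{lemma}

{\it Proof.} We first replace $K$ by the kernel of a partition. Choose $z_1,\dots,z_n$ independently with law $\omega=\omega_{x_k}$ and put
$$A_i=B(z_i,R)\setminus\bigcup_{j<i}B(z_j,R),\qquad K'=1-\sum_i1_{A_i}\otimes1_{A_i}.$$
The kernels $K$ and $K'$ can differ at $(z,w)$ for three reasons.
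\begin{itemize}
\item Both points lie in one $A_i$, and $d(z,w)>R$. Such pairs have measure at most $m$.
\item We have $d(z,w)\leq R$, and neither point lies in any $A_i$. The expected measure is at most $\max_{0\leq p\leq1}p(1-p)^n\leq1/n$.
\item We have $d(z,w)\leq R$, and some $B(z_i,R)$ contains exactly one of the points. The other is then at distance in $(R,2R]$ from $z_i$. The expected measure is at most $2nm$.
\end{itemize}
Let $n\to\infty$ with $nm\to0$. For a suitable choice of the $z_i$ we get $\|K-K'\|_{L^1}\to0$.

Order the sets $A_i$ by decreasing measure. Pass to a subsequence along which each $1_{A_i}$ converges weakly to a function $\phi_i$ on the unit sphere. Put $\phi_0=1-\sum_{i\geq1}\phi_i\geq0$ and
$$p_i=\int\phi_i\,d\omega,\qquad v_i=\int\phi_i\,e_z\,d\omega,\qquad a_i=p_i(1-p_i).$$
Then $\sum_{i\geq0}p_i=1$ and $\sum_{i\geq0}v_i=0$. A cap of measure $p$ has moment $p(1-p)$. Hence $|v_i|\leq a_i$, and for $0<p_i<1$ equality holds only if $\phi_i$ is the indicator of a cap.

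Since $\omega(A_i)\leq1/i$, we may pass to the limit in (\ref{deru}). The limits of $u$, $\frac12\Delta u$ and $\frac12\nabla u$ are, respectively,
$$p_0+\sum_{i\geq1}a_i,\qquad -4\sum_{i\geq1}|v_i|^2,\qquad -2\sum_{i\geq1}p_iv_i=v_0+\sum_{i\geq1}(1-2p_i)v_i .$$
If the first limit is zero, then $E\to0$ by (\ref{defE}). Otherwise the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\lim\frac{|\nabla u|^2}{4u}\leq\frac{|v_0|^2}{p_0}+\sum_{i\geq1}\frac{(1-2p_i)^2|v_i|^2}{a_i},
\end{equation}
where terms with $p_i=0$ are omitted. As $4a_i+(1-2p_i)^2=1$, we obtain
$$\lim E\geq\left(p_0-\frac{|v_0|^2}{p_0}\right)+\sum_{i\geq1}\left(a_i-\frac{|v_i|^2}{a_i}\right)\geq0 .$$

Suppose that equality holds. Since $|v_0|<p_0$ when $p_0>0$, we have $p_0=0$. Each non-zero $\phi_i$ is the indicator of a cap, with centre $n_i=v_i/a_i$. The caps are disjoint, so their centres are distinct. Equality in (\ref{CS}) means that the vectors $(1-2p_i)n_i$ all coincide. If this vector is zero, all $p_i$ equal $1/2$. If it is not, each $n_i$ is one of the two unit vectors parallel to it. In both cases there are exactly two caps, and they are complementary. Weak convergence of indicators to an indicator implies convergence in $L^1$, and the lemma follows. $\Box$

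\subsection{Roundness of the limit set}

Call $z\in\Omega$ {\it $\rho$-round} if, seen from $o_z$, the set $\Lambda$ is within Hausdorff distance $\rho$ of some round circle. This property is $\Gamma$-invariant.

\begin{theorem}\label{round}
For all $\e_0,\rho,\e>0$ there are $\kappa>0$ and $R_*$ with the following property. Let $\L=\Omega/\Gamma$ have injectivity radius at least $\e_0$, and suppose that
$$\area\{z\in\L:\inj(z)\leq R_*\}\leq\kappa\,\area(\L),\qquad\delta(\Gamma)\leq1+\kappa .$$
Then the points of $\L$ which are not $\rho$-round have area at most $\e\,\area(\L)$.
\end{theorem}

It suffices to consider a sequence $\L_k=\Omega_k/\Gamma_k$ such that $\limsup\delta(\Gamma_k)\leq1$ and $\area\{\inj\leq R\}=o(g)$ for every fixed $R$, and to show that the points which are not $\rho$-round have area $o(g)$. We omit the index $k$. By (\ref{sullivan}), $\lambda_0\to1$.

We first choose the parameter $R=R_k$. By Lemma \ref{geom}(d), the weight $\min(1,e^{-3t})$ has integral at most $Cg$ over $M$. The sum of the functions $m$ over $R=2^j$, $J\leq j<2J$, is at most one. So for one of these values of $R$ the weighted integral of $m$ is at most $Cg/J$. Letting $J=J_k$ tend to infinity slowly enough, we obtain $R\to\infty$ and
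\begin{equation}\label{choice}
\int_{M_T}m=o(g)\quad\hbox{for every }T,\qquad e^{2R}\,\area\{z\in\L:\inj(z)\leq6R\}=o(g).
\end{equation}

\subsubsection{Consequence of the spectral bound}

\begin{lemma}\label{defect}
For every $T\geq0$ we have $\int_{M_T}|E|=o(g)$.
\end{lemma}

{\it Proof.} By the first claim of Lemma \ref{caps}, the negative part of $E$ is uniformly small where $m$ is small. It is bounded everywhere. By (\ref{choice}), its integral over any fixed $M_{T'}$ is therefore $o(g)$.

Let $\chi$ be the piecewise linear function of $t$ which equals $1$ for $t\leq T$ and $0$ for $t\geq T+L$, where $L\geq1$. Integration by parts gives
$$\lambda_0\int_M\chi^2\psi^2\leq\int_M|\nabla(\chi\psi)|^2=\int_M|\nabla\chi|^2\psi^2-\int_M\chi^2\psi\Delta\psi .$$
Using $u\leq Ce^{-2t}$ and Lemma \ref{geom}(d), we get
$$\int_M\chi^2E\leq\int_M|\nabla\chi|^2u+(1-\lambda_0)\int_M\chi^2u\leq\frac{Cg}{L}+C(1-\lambda_0)(T+L)\,g .$$
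Let $k\to\infty$ and then $L\to\infty$. $\Box$

\subsubsection{Lower bound for the subsolution}

Lemma \ref{caps} says nothing at points where $u$ is small. We exclude such points by using the fact that $\L$ is the boundary of $M$.

\begin{lemma}\label{lower}
For every $\e>0$ there is $s>0$ such that $\area\{z\in\L:u(o_z)<s\}\leq\e g$ for all large $k$.
\end{lemma}

{\it Proof.} Define a $\Gamma$-invariant function $c(z_0,z_1,z_2)$ on $\Omega^3$ as follows. If the three points are pairwise within distance $R$ and $\inj(z_0)>2R$, it is the signed area of the geodesic triangle they span. Otherwise it is zero. Then $|c|\leq\pi$. The coboundary
$$\delta c=c(z_1,z_2,z_3)-c(z_0,z_2,z_3)+c(z_0,z_1,z_3)-c(z_0,z_1,z_2)$$
vanishes whenever the four points are pairwise within distance $R$ and all have $\inj>2R$.

By Lemma \ref{geom}(c), the boundary of $M_{T_0}$ is identified with $\L$. Attach a collar $\L\times[0,1]$ to it, and call the result $\widehat M$. To each point of the $\Gamma$-cover of $\widehat M$ we assign, equivariantly, a point $x\in\H$ and a probability measure $P$ on $\Omega$. On $\{t\leq T_0\}$ we take the point itself and $P=\omega_x$. At the point $(z,\theta)$ of the collar we take
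$$x=x_z(T_0),\qquad P=(1-\theta)\,\omega_x+\theta\,\nu_z .$$
Here $\nu_z$ is a probability measure with a fixed smooth radial density, supported in a ball $B(z,r_1)$ of small fixed radius. Both $P$ and its first derivatives along $\widehat M$ are dominated by $C\omega_x$.

Let $dP$ be the differential of $P$ along $\widehat M$. It is a $1$-form with values in measures of total mass zero. Define a piecewise smooth $2$-form on $\widehat M$ by
$$\alpha=\int_{\Omega^3}c(z_0,z_1,z_2)\,P(z_0)\,dP(z_1)\wedge dP(z_2).$$
Its restrictions to $\partial M_{T_0}$ from the two sides agree, and $|\alpha|\leq C$. Since $dP$ has mass zero,
$$d\alpha=\int_{\Omega^4}\delta c\;P(z_0)\,dP(z_1)\wedge dP(z_2)\wedge dP(z_3).$$
Consequently
\begin{equation}\label{dalpha}
|d\alpha|\leq C\,(u(x)+b(x)),\qquad\hbox{where }\ b(x)=\omega_x\{\inj\leq2R\}.
\end{equation}
On the part of $\L\times\{1\}$ where $\inj>3R$, the form $\alpha$ is given by an isometry invariant construction in the hyperbolic plane. So it equals $a\,dA$ there for a constant $a$. In the Euclidean plane $c=\frac12\det(z_1-z_0,z_2-z_0)$, and the same construction gives $a=1$. Thus $a\geq1/2$ if $r_1$ is small.

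Let $s<1/4$ and suppose that $u(x)\leq2s$. Then some ball $B(z,R)$ has $\omega_x$-measure at least $1-2s$. If $\inj(z)>3R$, it follows that $b(x)\leq2s$. Call $x$ exceptional if some ball $B(z,R)$ with $\inj(z)\leq3R$ has $\omega_x$-measure at least $1/2$.

The exceptional points have volume $o(g)$ in $\widehat M$. Indeed, let $x$ be exceptional, with $t(x)\leq T_0$. As $B(z,R)$ has area at most $Ce^R$, formula (\ref{poisson}) gives a point $w$ in it with $\beta(x,w)\leq Ce^{R/2}$. By Lemma \ref{geom}(b), all $w'\in B(w,1)$ satisfy $\dist(x,o_{w'})\leq R+C$, and they have $\inj(w')\leq6R$. By (\ref{unfold}), the exceptional volume in $M_{T_0}$ is at most $Ce^{2R}\area\{\inj\leq6R\}$, which is $o(g)$ by (\ref{choice}). If $x_{z'}(T_0)$ is exceptional, then $B(z',1)$ meets $B(z,R)$ by Lemma \ref{geom}(c), so $\inj(z')\leq6R$. This deals with the collar.

Let $\eta\geq0$ be a smooth function of $u(x)$, equal to $1$ for $u\leq s$ and to $0$ for $u\geq2s$. As $|\nabla u|\leq4u$, we can arrange that $|d\eta|\leq C$. The Stokes formula for $\eta\alpha$, together with (\ref{dalpha}), gives
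$$\area\{z\in\L:u(x_z(T_0))\leq s\}\leq Csg+C\,\vol\big(\widehat M\cap\{s\leq u\leq2s\}\big)+o(g).$$
We have $\vol(\widehat M)\leq Cg$. Hence for one of the values $s=4^{-j}$, $J\leq j<2J$, the middle term is at most $Cg/J$. It follows that
$$\area\{z\in\L:u(x_z(T_0))\leq4^{-2J}\}\leq Cg/J+o(g).$$
It remains to take $J$ large and to note that $u(o_z)\geq e^{-4T_0}u(x_z(T_0))$. $\Box$

\subsubsection{Proof of Theorem \ref{round}}

By (\ref{choice}), Lemma \ref{defect}, Lemma \ref{geom}(b),(e) and (\ref{unfold}),
$$\int_\L\int_{\dist(x,o_z)\leq1}(|E|+m)\,dx\,dA(z)=o(g).$$
So there are numbers $\theta_k\to0$ such that, for all $z$ outside a set of area $o(g)$, the unit ball about $o_z$ contains a point where $|E|+m\leq\theta_k$. Fix $s>0$. Let $Z_k$ be the set of those $z$ which have this property, satisfy $u(o_z)\geq s$, and are not $\rho$-round. By Lemma \ref{lower}, it is enough to show that $\area(Z_k)=o(g)$.

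Take any points $z_k\in Z_k$, and move $o_{z_k}$ to a fixed point $o\in\H$. By Lemma \ref{caps}, along a subsequence the kernels converge in $L^1$ to some $K_\Theta$. Hence $u$ converges, locally uniformly with its derivatives, to the function (\ref{model}). The distance from $o$ to the plane $\Pi$ is bounded in terms of $s$. We may also assume that the limit sets converge to a compact set $\Lambda_\infty$ in the Hausdorff metric.

We claim that $\Theta\subset\Lambda_\infty$. Otherwise a fixed disc centred on $\Theta$ lies in $\Omega_k$ for large $k$. By the Schwarz lemma, a smaller concentric disc has bounded diameter in the Poincar\'e metric of $\Omega_k$. As $R\to\infty$, the kernel $K$ vanishes on all pairs from this disc. This contradicts the convergence to $K_\Theta$.

Since $z_k$ is not $\rho$-round, $\Lambda_\infty$ also contains a point $\zeta$ at distance at least $\rho$ from $\Theta$. Join $\zeta$ by a geodesic to a point of $\Theta$. Let $y_j$ be the point of this geodesic at distance $j=1,2,\dots$ from $\Pi$, and let $V_j$ be the ball of radius $1/4$ about $y_j$. These balls are disjoint. By Lemma \ref{geom}(b), each of them lies in $\{t\leq C\}$ for large $k$. Their orthogonal projections to $\Pi$ stay within an absolute distance of the projection of $\zeta$. Thus they stay within a distance $D-1$ of $o$, where $D$ depends only on $\rho$ and $s$.

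The projection to $\Pi$ can be read off from $u$. Where $u(y)<1/2$ and $\nabla u(y)\neq0$, define
$$\Phi(y)=\exp_y\left(\ell\,\frac{\nabla u}{|\nabla u|}\right),\qquad\hbox{where }\ \ell>0,\quad u(y)=\frac1{2\cosh^2\ell}.$$
This map is $\Gamma$-equivariant. It converges to the projection to $\Pi$, uniformly on each $V_j$.

The sequence $z_k$ was arbitrary. So we have proved that for each $J$, all large $k$ and all $z\in Z_k$,
$$\vol\{y\in\H:\ t(y)\leq C,\ \dist(\Phi(y),o_z)\leq D\}\geq J/C .$$
Integrate over $Z_k$, and apply (\ref{unfold}) and Lemma \ref{geom}(d),(e). This gives $J\,\area(Z_k)\leq Ce^{2D}g$. Since $D$ does not depend on $J$, we conclude that $\area(Z_k)=o(g)$. $\Box$

\subsection{The involution}

Let $ds^2$ denote the Poincar\'e metric. Define a symmetric, $\Gamma$-invariant relation on $\Omega$ by
\begin{equation}\label{rel}
z\sim w\quad\hbox{if}\quad z\neq w\ \hbox{ and }\ x_z(s)=x_w(s)\ \hbox{ for some }|s|\leq1 .
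\end{equation}

\begin{lemma}\label{invol}
Let $z_0$ be $\rho$-round, with $\rho$ small enough in terms of $\e_0$. For every $z$ with $\dist(o_z,o_{z_0})\leq30$ there is a unique point $\sigma(z)$ with $z\sim\sigma(z)$, and $d(z,\sigma(z))\geq2$. The map $\sigma$ and the common point $x(z)$ in (\ref{rel}) depend smoothly on $z$. Moreover, the following hold with errors tending to zero as $\rho\to0$:
\begin{itemize}
\item $x(z)=o_z$, and $\sigma^*ds^2=ds^2$ in the $C^2$ norm;
\item $x(\cdot)$ is a local isometry, and one of the points $z,\sigma(z)$ is at distance $\dist(o_z,o_{z_0})$ from $z_0$.
\end{itemize}
\end{lemma}

{\it Proof.} Consider a sequence with $\rho\to0$, seen from $o_{z_0}$. Along a subsequence the limit sets converge to a circle or to a point. A point is impossible by the Schwarz lemma, since $\beta(o_{z_0},z_0)=1$ and $z_0$ stays away from $\Lambda$. So the limit is a circle $\Theta$.

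By the Carath\'eodory theorem for covering maps \cite{Hej}, the Poincar\'e metrics converge, locally uniformly with all derivatives, to those of the two discs bounded by $\Theta$. By Lemma \ref{geom}(a), all points $w$ with $\dist(o_w,o_{z_0})\leq32$ stay in a compact subset of these discs. This includes all possible solutions of (\ref{rel}).

In the limit $z\mapsto o_z$ maps each disc isometrically onto the plane $\Pi$, and $x_z(s)$ is the unit speed normal pointing to $z$. For each disc the map $(w,s)\mapsto x_w(s)$ is an embedding. Hence for large $k$ there is no solution $w\neq z$ in the disc containing $z$. In the other disc the limiting equation $x_w(s)=x_z(s)$ has the single solution $s=0$, with $w$ the reflection of $z$ in $\Theta$. This solution is non-degenerate in $(w,s)$, so the implicit function theorem applies. Finally $d(z,\sigma(z))\to\infty$, because the limiting metrics are complete. $\Box$

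\medskip
Fix $\rho$, depending only on $\e_0$, so that the errors in Lemma \ref{invol} are small. Call a point $z_0$ {\it good} if it is $\rho$-round and $\inj(z_0)\geq100$. Let $\O$ be the set of the points $o_{z_0}$ with $z_0$ good. For $j\leq10$ put
$$U_j=\{z:\ \dist(o_z,\O)<20,\ \ \dist(x(z),\O)<j\}.$$
These sets are invariant under $\Gamma$ and $\sigma$, and $U_1$ contains all good points. Thus $\sigma$ descends to an involution of their images in $\L$, which we denote by the same letters.

On $U_{10}\subset\L$ the involution moves every point by a distance at least $1$. Indeed, suppose that $d(\gamma z,\sigma z)<1$ for some $\gamma\in\Gamma$. Then $\gamma\neq1$. Applying $\sigma$ we get $d(\gamma\sigma z,z)<2$. Hence $\gamma^2$ moves both $z$ and $\sigma z$ by less than $3$. As $\Gamma$ is torsion-free, $\gamma^2\neq1$. But one of the points $z,\sigma z$ is within distance $12$ of a good point, a contradiction.

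\subsection{Counting the coverings}

\begin{lemma}\label{count}
For each $g$ and $\e>0$ there is a list of at most $C^g\,g^{(1+C\e)g}$ abstract graphs with the following property. Suppose that the points of $\L$ which are not good have area at most $\e\,\area(\L)$. Then $\L$ has a cell decomposition with at most $Cg$ cells, whose $1$-skeleton contains a graph $\G$ from the list such that $\L\setminus\G$ is a union of open discs. The faces have diameter less than $\e_0/10$, and the numbers of sides of faces, the degrees of vertices and the lengths of edges are at most $C$.
\end{lemma}

{\it Proof.} Using a cut-off function, choose a metric on $\L$ which is $C^2$-close to $ds^2$ and equals $\frac12(ds^2+\sigma^*ds^2)$ on $U_6$. Then $\sigma$ is an isometry of $U_6$.

Let $r>0$ be small in terms of $\e_0$. Choose a maximal $\sigma$-invariant $r$-separated subset of $U_5$, and extend it to a maximal $r$-separated subset of $\L$. No new point lies in $U_5$, since it could have been added together with its image under $\sigma$. The Voronoi cells of this set form a cell decomposition with the stated bounds.

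Let $Y$ be the union of the closed faces with centres in $U_3$. It is a subcomplex on which $\sigma$ acts, moving every cell off itself. The other faces contain no good points, so their number $b$ is at most $C\e g$.

The dual graph of $Y$ has at most $Cb+1$ components, since the dual graph of the whole decomposition is connected. Choose a maximal forest in its quotient by $\sigma$, and lift it to a $\sigma$-invariant forest. Erase from the $1$-skeleton the edges dual to this forest, and call the remaining graph $\G$. Its complement consists of at most $Cb+2$ discs. Hence $\G$ is connected, and $-\chi(\G)\leq2g+Cb$.

The graph $\G_0=\G\cap Y$ is $\sigma$-invariant, and $\G$ is obtained from it by adding at most $Cb$ vertices and edges. So $\G_0$ has at most $Cb+1$ components, and $-\chi(\G_0)\leq2g+Cb$. It is a double covering of $\G_0/\sigma$. Therefore the first Betti number of $\G_0/\sigma$ is at most $p=g+Cb+1$.

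Let $n\leq Cg$ bound the numbers of vertices and edges. To specify $\G_0/\sigma$ we give a spanning forest ($C^n$ choices), the multiset of initial vertices of the remaining edges ($4^n$ choices), and their final vertices ($n^p$ choices). There are at most $2^n$ double coverings $\G_0$, and at most $C^nn^{Cb}$ ways to add the other vertices and edges. The product is at most $C^gg^{(1+C\e)g}$. $\Box$

\medskip
{\it Proof of Theorem \ref{main}.} Let $\e_0<1$ be a lower bound for the injectivity radius of $\Sigma$, and hence of all its coverings. Choose $\e$ so that $C\e\leq1/2$ in the exponent of Lemma \ref{count}. Apply Theorem \ref{round} with $\rho$ as fixed above and with $\e/2$ in place of $\e$. We may assume that $R_*\geq100$ and $\kappa\leq\e/2$.

We use two known facts on random $N$-sheeted coverings of $\Sigma$. With probability tending to one the covering is connected \cite{LS}, and so has genus $g=N(h-1)+1$. For fixed $R_*$ and $\kappa$, with probability tending to one, $\area\{\inj\leq R_*\}\leq\kappa\,\area(\L)$ (the Benjamini--Schramm convergence proved in \cite{MaPu}).

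Consider a covering with these two properties and with $\delta(\L)<1+\kappa$. By Theorem \ref{round} and Lemma \ref{count}, it contains a graph $\G$ from a list of at most $C^gg^{3g/2}$ graphs, and $\pi_1(\G)\to\pi_1(\L)$ is onto. From now on $C$ may depend on $\Sigma$.

Join a base point of $\Sigma$ to the projection of each vertex of $\G$ by a shortest path. Each oriented edge of $\G$ then defines a loop in $\Sigma$ of bounded length, hence an element of a fixed finite subset of $\pi_1(\Sigma)$. The abstract graph with these labels determines the subgroup $\pi_1(\L)\subset\pi_1(\Sigma)$ up to conjugation. So our coverings give at most $C^gg^{3g/2}$ conjugacy classes of subgroups. Each class corresponds to at most $N!$ homomorphisms to $S_N$.

On the other hand, the Frobenius--Hurwitz formula gives
$$|{\rm Hom}(\pi_1(\Sigma),S_N)|=(N!)^{2h-1}\sum_{V}(\dim V)^{2-2h}\geq N!\,(N/e)^{2g-2}\geq N!\;C^{-g}g^{2g},$$
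where $V$ runs over the irreducible representations of $S_N$. The coverings under consideration therefore have probability at most $C^gg^{-g/2}$, which tends to zero. $\Box$

\begin{remark}\rm
The proof uses compactness, so it gives no numerical values for $\kappa$ and $g_0$. It also does not decide whether every Riemann surface is uniformized by a classical Schottky group, since such groups may have dimension greater than one. It shows that this question cannot be settled by finding uniformizations of dimension less than one.
\end{remark}

\section{Applications of the main theorem}

\subsection{Weil--Petersson random surfaces}

\begin{theorem}\label{WP}
Let $\kappa_g\to0$. The probability that $\delta(\L)\leq1+\kappa_g$, for the normalized Weil--Petersson measure on the moduli space ${\cal M}_g$, tends to zero as $g\to\infty$.
\end{theorem}

{\it Proof.} We use three known facts. The volume of ${\cal M}_g$ is at least $C^{-g}g^{2g}$ \cite{Mir}. For small $\e_0$ and large $g$, the injectivity radius is less than $\e_0$ with probability $O(\e_0^2)$ \cite{Mir}. For every fixed $R$, the ratio $\area\{\inj\leq R\}/\area(\L)$ tends to zero in probability \cite{Monk}. It is therefore enough to show, for fixed $\e_0$, that the surfaces to which Lemma \ref{count} applies with $C\e\leq1/2$ have volume at most $C^gg^{3g/2}$.

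The abstract graph $\G$ determines the whole cell decomposition up to $C^g$ choices. These are the cyclic orders at the vertices, and the erased edges, which are non-crossing diagonals of the complementary discs. Choose a frame at the centre of each face. The transition isometries between adjacent faces lie in a fixed compact subset of $PSL_2({\mathbb R})$, so specifying them to a fixed accuracy costs another factor $C^g$. If two surfaces have the same data, their isometric charts can be glued by a partition of unity to a quasiconformal homeomorphism, whose dilatation tends to one as the accuracy improves. Thus our surfaces lie in $C^gg^{3g/2}$ Teichm\"uller balls of any prescribed small radius.

Each such ball has Weil--Petersson volume at most $C^g$. By the Ahlfors--Weill theorem, it lies in the image of the set of harmonic Beltrami differentials $\mu$ on its centre with $\|\mu\|_\infty\leq r_2$, where $r_2$ is a small absolute constant. The corresponding quasiconformal maps change the hyperbolic area element by a uniformly bounded factor \cite[Ch.~1]{TT}. The Weil--Petersson norm of a tangent vector is at most the $L^2$ norm of any Beltrami differential representing it. So this parametrization is Lipschitz for the $L^2$ norm, with an absolute constant. Its domain lies in a Euclidean ball of dimension $6g-6$ and radius $O(\sqrt g)$, and such a ball has volume at most $C^g$. $\Box$

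\subsection{The canonical bidifferential on Hurwitz spaces}

Let $H_{g,N}$ be the Hurwitz space of $N$-sheeted simply branched coverings of the sphere of genus $g$. Its tau-function is defined by the values, at the ramification points, of the Bergman projective connection, which is the regular part of $W$ on the diagonal \cite{KK}.

\begin{corollary}\label{series}
Let $g\geq g_0$ and $2N\geq g+2$. There is a non-empty open subset of $H_{g,N}$ such that, for every covering in it and every Schottky group $\Gamma$ uniformizing its source,
$$\sum_{\gamma\in\Gamma}|\gamma'(z)|^s=\infty\qquad\hbox{for all }\ s\leq1+\kappa/2 .$$
In particular the series (\ref{burnside}) converges absolutely for no choice of $\Gamma$.
\end{corollary}

Here $z\in\Omega$, and the coordinate is chosen so that $\infty\in\Omega$.

\medskip
{\it Proof.} A $Q$-quasiconformal deformation of $\L$ lifts to a $Q$-quasiconformal deformation of any uniformizing group. Such maps of the sphere are H\"older continuous with exponent $1/Q$, so $\delta(\Gamma)$ changes by a factor of at most $Q$. By Theorem \ref{main}, the inequality $\delta(\L)>1+\kappa/2$ thus holds on a non-empty open subset of ${\cal M}_g$. For $2N\geq g+2$ the map $H_{g,N}\to{\cal M}_g$ is dominant, so the preimage of this set is not empty. The critical exponent of the series $\sum|\gamma'(z)|^s$ equals $\delta(\Gamma)$ (see \cite{BJ}). Finally, the denominators in (\ref{burnside}) are bounded. $\Box$

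\subsection{Determinant of the Laplacian in the Poincar\'e metric}

On the Schottky space the determinant of the Laplacian is given by Zograf's formula \cite{MT}
\begin{equation}\label{det}
\det\Delta=c_g\,\{\det\Im\B\}\;e^{-S/12\pi}\,|F|^2 .
\end{equation}
Here $\B$ is the matrix of $b$-periods, $S$ is the classical Liouville action, and $F$ is a holomorphic function which equals the product (\ref{zograf}) where $\delta(\Gamma)<1$. The formula of \cite{KK} has the same shape, with $F$ replaced by the tau-function and the action replaced by a regularized Dirichlet integral on the covering.

\begin{corollary}
For the surfaces of Theorem \ref{main}, and for a Weil--Petersson random surface with probability tending to one as $g\to\infty$, the product (\ref{zograf}) converges absolutely for no Schottky uniformization.
\end{corollary}

{\it Proof.} Absolute convergence requires $\sum_{\{\gamma\}}|q_\gamma|<\infty$. We have $|q_\gamma|=e^{-l(\gamma)}$, where $l(\gamma)$ is the length of the corresponding closed geodesic in $M$. The number of primitive closed geodesics of length at most $L$ has exponential growth rate $\delta(\Gamma)$. So the sum diverges when $\delta(\Gamma)>1$, and Theorems \ref{main} and \ref{WP} apply. $\Box$

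\medskip
Thus for most surfaces of large genus the function $F$ in (\ref{det}) is reached from its product expansion only by analytic continuation, whichever handlebody is chosen. The theta-functional formula of \cite{KK} has no such restriction. It would be interesting to find the least genus in which $\delta(\L)>1$ occurs, and to decide whether $\delta(\L)$ tends to $2$ for typical surfaces.

\end{document}
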